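\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{A Szeg\H{o}-Weinberger inequality\\ for Poincar\'e-Sobolev constants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We ask which open set $\Omega\subset\R^N$ of given volume has the
smallest constant in the Poincar\'e-Sobolev inequality
$\|u-u_\Omega\|_p\le C\|\nabla u\|_2$. For $p=2$ it is the ball, by the theorem
of Szeg\H{o} and Weinberger. We prove that in dimensions $N\ge18$ the ball is the
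unique optimal set for every $p$ from $2$ up to and including the critical
exponent $2N/(N-2)$. In dimensions $2\le N\le17$ we prove the same for
$2\le p\le9/4$. No regularity, convexity or symmetry of $\Omega$ is assumed, and
the inequality comes with an explicit remainder, quadratic in the Fraenkel
asymmetry. The proof rests on new pointwise information on the shape of the
extremal functions in the ball.
\end{abstract}

\section{Introduction and main results}

Let $N\ge2$, and let $\Omega\subset\R^N$ be a nonempty open set of finite measure.
Put $2^*=2N/(N-2)$ if $N\ge3$ and $2^*=\infty$ if $N=2$. For finite
$p\in[2,2^*]$ we consider
\begin{equation}\label{eq:def}
\Lambda_p(\Omega)=\inf\Bigl\{\frac{\|\nabla u\|_2^2}{\|u\|_p^2}\::\:
u\in H^1(\Omega)\cap L^p(\Omega),\ u\ne0,\ \int_\Omega u=0\Bigr\}.
\end{equation}
Thus $1/\Lambda_p(\Omega)$ is the least $C$ for which
$\|u-u_\Omega\|_p^2\le C\|\nabla u\|_2^2$, where $u_\Omega$ is the mean value of
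$u$. We are interested in the sets of given volume which maximize $\Lambda_p$.

If the condition $\int_\Omega u=0$ is replaced by a Dirichlet condition, Schwarz
symmetrization settles the corresponding isoperimetric problem for all $p$ at
once. It gives no such information on \eqref{eq:def}. For $p=2$, the number
$\Lambda_2(\Omega)$ is the first nontrivial Neumann eigenvalue, and the ball is
the maximizer by the work of Szeg\H{o} \cite{Sz} and Weinberger \cite{We}. Their
proofs use that the extremal functions in the ball are explicit and form an
$N$-dimensional linear space. Neither fact is available for $p>2$. The basic
information on the extremal functions in this case is due to Gir\~ao and Weth.

\begin{Thm}[{see \cite[Proposition 1.2 and Theorem 1.3]{GW}}]\label{thm:GW}
Let $B\subset\R^N$ be the unit ball and let $p\in[2,2^*]$ be finite. Then
$\Lambda_p(B)$ is attained. Every minimizer $u$ belongs to $C^3(\overline B)$, and
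there is a unit vector $e$ such that $u(x)$ depends only on $|x|$ and $x\cdot e$,
and $\partial_eu>0$ on $\overline B\setminus\{\pm e\}$.
\end{Thm}

We call $e$ the axis of $u$. Gir\~ao and Weth also showed that minimizers are odd
for $p$ close to $2$, but not for $N=2$ and large $p$. The aim of the present
paper is to pass from the shape of the optimal function to the shape of the
optimal domain. We measure the distance of $\Omega$ from a ball by the Fraenkel
asymmetry
\[
\cA(\Omega)=\inf\Bigl\{\frac{|\Omega\,\triangle\,B'|}{|\Omega|}\::\:
B'\text{ a ball with }|B'|=|\Omega|\Bigr\}\le2 .
\]
Our main result is the following.

\begin{Thm}\label{thm:main}
Let $2\le p\le2^*$ if $N\ge18$, and let $2\le p\le9/4$ if $2\le N\le17$. Then
every open set $\Omega\subset\R^N$ with $|\Omega|=|B|$ satisfies
\begin{equation}\label{eq:main}
\Lambda_p(\Omega)\le\Bigl(1-\frac{\cA(\Omega)^2}{4000\,N}\Bigr)\Lambda_p(B).
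\end{equation}
In particular $\Lambda_p(\Omega)\le\Lambda_p(B)$, with equality only if $\Omega$
is a ball up to a null set.
\end{Thm}

The quantity $|\Omega|^{\frac2p+\frac2N-1}\Lambda_p(\Omega)$ is invariant under
dilations. So the volume constraint disappears at the critical exponent.

\begin{Cor}
Let $N\ge18$. Among all open subsets of $\R^N$ of finite measure, balls have the
smallest constant in the critical inequality
$\|u-u_\Omega\|_{2^*}\le C\|\nabla u\|_2$. Up to null sets, no other set has this
property.
\end{Cor}

\begin{Rem}
(i) For $N\ge18$, Theorem~\ref{thm:main} covers all the exponents of
Theorem~\ref{thm:GW}. We do not settle the case $N\le17$, $p>9/4$, and we do not
claim that the numbers $18$ and $9/4$ are optimal.

(ii) The case $p>2$ does not reduce to $p=2$ by H\"older's inequality. That
argument gives $\Lambda_p(\Omega)\le|B|^{1-2/p}\Lambda_2(B)$, and the right hand
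side is strictly larger than $\Lambda_p(B)$.

(iii) For $p=2$, an inequality of the form \eqref{eq:main} was proved by Brasco and
Pratelli \cite{BP}, who also showed that the exponent $2$ of the asymmetry is sharp
in that case. The Dirichlet counterpart for subcritical $p$ is due to Brasco,
De Philippis and Velichkov \cite{BDV}.

(iv) On the way we show that minimizers in $B$ are odd for the exponents of
Theorem~\ref{thm:main}, see Proposition~\ref{prop:odd}. Our method needs this. It
fails for $N=2$ and large $p$ by \cite{GW}, and for $N=3$ and $p$ close to $6$ by a
recent result of Zhang \cite{Zh}.
\end{Rem}

Let us mention other work on nonlinear versions of the Szeg\H{o}-Weinberger
inequality. Brasco, Nitsch and Trombetti \cite{BNT} discuss the problem for the
$q$-Laplacian and point out the role of linearity in the classical proof. Their
results imply that, for convex $\Omega$ and subcritical $p$, $\Lambda_p(\Omega)$ is
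less than the \emph{Dirichlet} constant of the ball of the same volume. This bound
is not sharp. For convex sets, sharp results are known in the limiting cases $q=1$
(in the plane) \cite{EFKNT} and $q=\infty$ \cite{EKNT}, where the problem becomes
geometric. A weighted version of \eqref{eq:def} is studied in \cite{BCCM}, with an
isoperimetric inequality for $p=2$. We know of no earlier result which identifies
the maximizer of \eqref{eq:def} for some $p>2$.

We now describe the proof. As in \cite{We}, we extend the minimizer with axis $e$
to $\R^N$ so that it is constant along rays outside $B$, and we use it as a test
function on $\Omega$. Weinberger's sum over $N$ coordinate directions is replaced
by an average over all $e\in S^{N-1}$. A Pohozaev identity on concentric balls
shows that, on average, there is a definite gain from moving mass out of $B$.
There are also two losses, both absent for $p=2$. First, no choice of the origin
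need give mean value zero to all the test functions. Second, the numerator and the
denominator in \eqref{eq:def} involve different powers, and Jensen's inequality
goes in the wrong direction. After centering, the main part of both losses comes
from spherical harmonics of degree at least two. We show that their sum is at most
a fixed fraction of the gain, for every $\Omega$. This requires pointwise bounds on
the angular profile of the minimizer which are uniform in $N$. To get them we
differentiate the equation and use the second variation, in the spirit of
\cite{GW}, and combine this with a barrier and a continuity argument in $p$.

The paper is organized as follows. Section~\ref{sec:odd} treats antisymmetry and
uniqueness of minimizers in $B$. The pointwise bounds are proved in
Section~\ref{sec:profile}, and in Section~\ref{sec:spheres} we turn them into
estimates on spheres. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.
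The appendix contains an elementary inequality needed for the barrier.

Throughout the paper we put
\[
\eps=p-2,\qquad \eps_N=\min\{1/4,\,2^*-2\},\qquad \eta=\min\{1,\,18/N\},
\]
and we assume $0\le\eps\le\eps_N$. This is the hypothesis of
Theorem~\ref{thm:main}. Note that
\begin{equation}\label{eq:eta}
\eps_N\le\eta/4,\qquad 1-2/p\le\eta/9 .
\end{equation}
From now on, integrals and norms on subsets of $\R^N$ refer to the measure
$dm=dx/|B|$. The infimum in \eqref{eq:def} then becomes
$\lambda_p(\Omega)=|B|^{2/p-1}\Lambda_p(\Omega)$, and we write
$\lambda=\lambda_p(B)$. We denote by $\av{h}$ the average of $h$ over $S=S^{N-1}$,
and we put $|h|_S=\av{h^2}^{1/2}$. Finally, $\Pi$ is the orthogonal projection in
$L^2(S)$ onto the spherical harmonics of degree at least two, and
\[
d=(N-1)(N+2)/2 .
\]
For each $k\ge2$, the space of spherical harmonics of degree $k$ has dimension at
least $d$.

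\section{Antisymmetry and uniqueness of minimizers}\label{sec:odd}

Let $J=\{p\in[2,2+\eps_N]:p<2^*\}$. In this section we prove the following
explicit version of \cite[Theorem 1.3(d)]{GW}.

\begin{Prop}\label{prop:odd}
There is exactly one minimizer $u=u_p$ on $B$ with axis $e_N$ and $\|u\|_p=1$. It
is odd in $x_N$, positive for $x_N>0$, and solves
\begin{equation}\label{eq:pde}
-\Delta u=\lambda|u|^\eps u\quad\text{in }B,\qquad
\partial_\nu u=0\quad\text{on }\partial B .
\end{equation}
The map $p\mapsto u_p$ is continuous from $J$ to $C^1(\overline B)$.
\end{Prop}

Let $\cE$ be the eigenspace of the first nontrivial Neumann eigenvalue of $B$. It
consists of the products of one radial function with the linear functions. We use
the Sobolev inequality on the sphere \cite{Be,BV}: for the uniform probability
measure on $S^n$, $n\ge3$, and $2\le p\le2n/(n-2)$,
\begin{equation}\label{eq:sob}
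\|h\|_p^2\le\|h\|_2^2+\frac{p-2}{n}\|\nabla h\|_2^2 .
\end{equation}

\begin{Lem}\label{lem:gap}
We have $\lambda\le N+1+\frac3{N+5}$. If $h\in H^1(B)\setminus\{0\}$ is orthogonal
in $L^2(B)$ to the constants and to $\cE$, then
$(p-1)\lambda\|h\|_p^2<\|\nabla h\|_2^2$.
\end{Lem}

\begin{proof}
The function $\psi=x_N(1-|x|^2/3)$ satisfies the Neumann condition and
$-\Delta\psi=\frac{2N+4}{3}x_N$. By the H\"older and Cauchy-Schwarz inequalities,
\[
\lambda\le\frac{\|\nabla\psi\|_2^2}{\|\psi\|_2^2}
\le\frac{2N+4}{3}\,\frac{\int_Bx_N^2}{\int_Bx_N\psi}
=\frac{(N+2)(N+4)}{N+5}=N+1+\frac3{N+5}.
\]
The coordinate projection $S^{N+1}\to\overline B$ is $1$-Lipschitz and carries the
uniform measure to $m$. If a function on $B$ is orthogonal to $1,x_1,\dots,x_N$,
its pullback contains only harmonics of degree at least two, so its Rayleigh
quotient is at least $2N+4$. Since $\dim\cE=N$, the max-min principle gives
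$\|h\|_2^2\le\|\nabla h\|_2^2/(2N+4)$ for $h$ as in the statement.

If $N\le17$, the same projection shows that \eqref{eq:sob} holds on $B$ with
$n=N+1$. If $N\ge18$, it holds on $B$ with $n=N$. To see this, map
$(\omega\sin\vartheta,\pm\cos\vartheta)\in S^N$, where $\omega\in S$ and
$0\le\vartheta\le\pi/2$, to $r(\vartheta)\omega$, where
\[
r(\vartheta)^N=\frac1{j}\int_0^\vartheta\sin^{N-1}s\,ds,\qquad
j=\int_0^{\pi/2}\sin^{N-1}s\,ds .
\]
This map carries the uniform measure to $m$. The quotient
\[
(r/\sin\vartheta)^N=\frac1j\int_0^1s^{N-1}(1-s^2\sin^2\vartheta)^{-1/2}\,ds
\]
increases from $1/(Nj)$ to $1$. Hence $r\le\sin\vartheta$ and
$r'=(\sin\vartheta/r)^{N-1}/(Nj)\le1$, so the map is $1$-Lipschitz.

In both cases $\lambda<N+\frac32\le\frac76n$, and therefore
\[
(p-1)\lambda\Bigl(\frac1{2N+4}+\frac{\eps}{n}\Bigr)
\le\frac54\Bigl(\frac12+\frac7{24}\Bigr)<1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:odd} (completed)]
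Let $u,v$ be minimizers with $\|u\|_p=\|v\|_p=1$. Put $w=u-v$ and
\[
V=(p-1)\int_0^1|su+(1-s)v|^\eps\,ds,\qquad
Q(h,k)=\int_B(\nabla h\cdot\nabla k-\lambda Vhk).
\]
Subtracting the Euler equations, we get $Q(w,h)=0$ for all $h$ with mean value
zero. H\"older's inequality gives $\int_BVh^2\le(p-1)\|h\|_p^2$. So $Q(h,h)>0$ for
all $h$ as in Lemma~\ref{lem:gap}.

First take $v(x)=-u(-x)$. Then $w$ is even and has mean value zero, so it is
orthogonal to the constants and to $\cE$. Hence $w=0$. Thus $u$ is odd, and the
Lagrange multiplier of the constraint $\int_Bu=0$ vanishes. This gives
\eqref{eq:pde}. If the axis is $e_N$, Theorem~\ref{thm:GW} shows that $u$ is odd in
$x_N$ and has the sign of $x_N$.

Next suppose that $u\ne v$ both have axis $e_N$. They have the same sign, so
$V\ge|u|^\eps$ and $Q(u,u)\le0$. Hence $Q$ is nonpositive on the two-dimensional
span of $u$ and $w$. By axial symmetry, orthogonality to $\cE$ is a single linear
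condition on this span. This contradicts Lemma~\ref{lem:gap}.

Finally, by elliptic estimates for subcritical equations, the functions $u_p$ are
relatively compact in $C^1(\overline B)$ when $p$ ranges over a compact subset of
$J$. Limits of normalized minimizers with axis $e_N$ are again such minimizers. So
continuity follows from uniqueness.
\end{proof}

\section{Pointwise bounds for the angular profile}\label{sec:profile}

From now on $p\in J$; the critical exponent will be reached by a limit at the end
of Section~\ref{sec:proof}. We regard $u=u_p$ as a function of $r=|x|$ and
$t=x_N/|x|$, and we put
\[
f=|u|^\eps u,\qquad W=\lambda|u|^\eps,\qquad y=\sqrt{N+2}\,|t|,\qquad
b=\tfrac35\eps_N\sqrt{N+2}.
\]
The number $b$ is largest for $N=18$, so $b\le\frac3{20}\sqrt{20}<0.68$.

\begin{Prop}\label{prop:profile}
For $0<r\le1$ and $0<t<1$ the following holds.
\begin{itemize}
\item[{\rm(a)}] $u_r\ge0$, and both $u/t$ and $u_r/t$ are nondecreasing in $t$.
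\item[{\rm(b)}] $u_t\le(1/t+b)u$ and $u^\eps\le1+y/6$.
\end{itemize}
\end{Prop}

Let $L=-\Delta-(1+\eps)W$, and let
$q(h)=\int_B\bigl(|\nabla h|^2-(1+\eps)Wh^2\bigr)$. Since $\partial_Nu$ is a
positive solution of $L\partial_Nu=0$, we have $q\ge0$ on $H^1_0(B)$. We also have
$q(h)\ge0$ if $h\in H^1(B)$ vanishes for $x_1\le0$. Indeed, the odd reflection of
$h$ in $x_1$ is orthogonal to $1$ and to $f$, so this is the second order condition
for the minimizer $u$.

Let $O=\{x\in B:x_1>0,\ x_N>0\}$. We denote by $\Sigma_0$ the part of $\partial O$
where $x_1x_N=0$, and by $\Sigma_1$ the rest of $\partial O$.

\begin{Lem}\label{lem:mp}
Let $\Xi\in C(\overline O)\cap C^2(O\cup\Sigma_1)$ and
$\kappa\in C(O\cup\Sigma_1)$, with $\kappa\ge1$. Suppose that $(L+\kappa)\Xi\le0$
in $O$, that $\Xi=0$ on $\Sigma_0$, and that either $\Xi=0$ on $\Sigma_1$ or
$\partial_\nu\Xi=0$ on $\Sigma_1$. Then $\Xi\le0$.
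\end{Lem}

\begin{proof}
For $s>0$, the function $h=(\Xi-s)_+$ vanishes near $\Sigma_0$. We extend it by
zero to $B$. Testing the inequality with $h$ gives
$q(h)+\int_Bh^2\le s(1+\eps)\int_BWh$. Now use $q(h)\ge0$ and let $s\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:profile}(a)]
The function $v=x\cdot\nabla u$ satisfies $Lv=2\lambda f>0$ in the upper half-ball
and vanishes on its boundary. Testing there with $v_-=\max\{-v,0\}$ gives
$2\lambda\int fv_-=-q(v_-)\le0$. Hence $u_r\ge0$.

For $\beta\ge0$ we put
\[
\Xi_\beta=\frac{x_1}{r}\Bigl(u_t-\Bigl(\frac1t+\beta\Bigr)u\Bigr)
=x_N(x_1\partial_N-x_N\partial_1)\frac{u}{x_N}-\beta\frac{x_1}{r}u .
\]
The function $u/x_N$ belongs to $C^2(\overline B)$ and is even in $x_1$, and $u$ is
smooth on $\overline B\cap\{x_N>0\}$. So $\Xi_\beta$ and $r\partial_r\Xi_0$ have the
regularity required in Lemma~\ref{lem:mp} and vanish on $\Sigma_0$. Since
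$u_r(1,\cdot)=0$, we have $\partial_r\Xi_\beta=0$ on $\Sigma_1$.

The spherical Laplacian acts on $h(t)$, and on the factor $h$ in
$\frac{x_1}rh(t)$, respectively by
\[
A=(1-t^2)\partial_t^2-(N-1)t\partial_t\qquad\text{and}\qquad
A_1=A-2t\partial_t-(N-1).
\]
Direct computation gives $A_1\partial_t=\partial_tA$ and, with $\ell=1/t+\beta$,
\[
A_1(\ell u)=\ell Au-\Bigl(\frac2{t^2}+2\beta t\Bigr)(u_t-\ell u)
-\beta\Bigl(\frac2{t^2}+N+1+2\beta t\Bigr)u .
\]
With $\kappa_\beta=(2/t^2+2\beta t)/r^2$, equation \eqref{eq:pde} therefore yields
\begin{equation}\label{eq:Xi}
(L+\kappa_\beta)\Xi_\beta=\frac{x_1u}{r^3t}
\Bigl[\eps r^2W(1+\beta t)-\beta\Bigl(\frac2t+(N+1)t+2\beta t^2\Bigr)\Bigr].
\end{equation}
For $\beta=0$ the right hand side is nonnegative. So $\Xi_0\ge0$ by
Lemma~\ref{lem:mp}, which says that $u/t$ is nondecreasing in $t$.

Now multiply \eqref{eq:Xi} with $\beta=0$ by $r^2$ and apply $r\partial_r$. This
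operator commutes with $r^2\Delta$, so
\[
r^2(L+\kappa_0)(r\partial_r\Xi_0)
=(1+\eps)\,\Xi_0\,r\partial_r(r^2W)+\frac{\eps x_1}{rt}\,r\partial_r(r^2Wu)\ge0 .
\]
Lemma~\ref{lem:mp} gives $\partial_r\Xi_0\ge0$. Thus $u_r/t$ is nondecreasing
in $t$.
\end{proof}

Before proving (b), we look at the components of degree one,
\[
g(r)=\sqrt N\,\av{t\,u(r,\cdot)},\qquad F(r)=\lambda\sqrt N\,\av{t\,f(r,\cdot)}.
\]

\begin{Lem}\label{lem:g}
The function $g$ is concave, $g/r$ is strictly decreasing, and
\[
g(1)(1-r^2)\le g'(r)\le g(r)/r,\qquad N g(1)^2<N+2 .
\]
\end{Lem}

\begin{proof}
By \eqref{eq:pde},
\begin{equation}\label{eq:g}
-g''-\frac{N-1}{r}g'+\frac{N-1}{r^2}g=F,\qquad g(0)=g'(1)=0 .
\end{equation}
For $\zeta=g/r$ this reads $-(r^{N+1}\zeta')'=r^NF$, so
$-\zeta'(r)=\int_0^1s^NF(sr)\,ds$. By part (a), $F$ is positive and nondecreasing.
Hence $\zeta'<0$ and $\zeta''\le0$. It follows that $g'\le g/r$ and
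\[
g''\le2\zeta'=\frac2r(g'-\zeta)\le\frac2r\bigl(g'-g(1)\bigr).
\]
So $g$ is concave and $(g(1)-g')/r^2$ is nondecreasing. Comparison with $r=1$ gives
the lower bound for $g'$. Finally,
$1\ge\|u\|_2^2\ge\int_Bg^2>g(1)^2\int_Br^2=\frac{N}{N+2}g(1)^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:profile} (completed)]
Let $K(p)$ be the supremum of $u_p/(te^{bt})$ over the upper half-ball. It is a
continuous function of $p\in J$ by Proposition~\ref{prop:odd}. Since
$u_2=\sqrt N\,g(r)t$, Lemma~\ref{lem:g} gives $K(2)<\sqrt{N+2}$.

Suppose that $K(p)\le\sqrt{N+2}$, that is, $u\le ye^{bt}$. By Lemma~\ref{lem:app}
in the appendix, $u^\eps\le1+y/6$, and the right hand side of \eqref{eq:Xi} is
nonpositive for $\beta=b$. So $\Xi_b\le0$ by Lemma~\ref{lem:mp}, and (b) holds for
this $p$. Now $u/(te^{bt})$ is nonincreasing in $t$, while $u/t$ is nondecreasing.
Therefore
\[
\frac{u(r,t)}{te^{bt}}\le\lim_{s\searrow0}\frac{u(r,s)}{s}
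\le N\av{t\,u(r,\cdot)}\le\sqrt N\,g(1)<\sqrt{N+2}.
\]
Thus $K$ never takes the value $\sqrt{N+2}$ on the interval $J$. Hence
$K<\sqrt{N+2}$ on $J$, and (b) holds for all $p\in J$.
\end{proof}

\section{Estimates on concentric spheres}\label{sec:spheres}

Let $G=r^{-2}(1-t^2)u_t^2$ be the tangential part of $|\nabla u|^2$. We put
\[
T(r)=\av{G(r,\cdot)},\qquad P(r)=\av{|u(r,\cdot)|^p},\qquad \gamma=T(1)/\lambda,
\]
and we define the constants
\[
\sigma^2=0.64+\frac{1.64}{d},\qquad
c=0.96\ \text{ if }N=2,\qquad c=\frac{1.92\,(N-2)}{N(N-1)}\ \text{ if }N\ge3 .
\]
By Proposition~\ref{prop:profile}(a), the functions $P$, $|u(r,\cdot)|_S$ and
$|f(r,\cdot)|_S$ are nondecreasing in $r$. The next proposition collects the
remaining properties of $u$ which we need.

\begin{Prop}\label{prop:sph}
For $0<r\le1$ we have
\begin{itemize}
\item[{\rm(a)}] $\frac16\le\gamma\le1.0225\,\frac{N-1}{N}$ and
$T(r)/\lambda\ge0.96\,\gamma$;
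\item[{\rm(b)}] $2\,\sup_s|\Pi u(s,\cdot)|_S\;\sup_s|\Pi f(s,\cdot)|_S
\le0.089\,\eta\gamma$;
\item[{\rm(c)}] $|\Pi G(r,\cdot)|_S\le\sigma T(r)$;
\item[{\rm(d)}] $T(r)/\lambda-\gamma+\frac2p\bigl(P(1)-P(r)\bigr)
\ge\gamma c\,(1-r^N)$.
\end{itemize}
\end{Prop}

\begin{proof}
We repeatedly use Chebyshev's inequality for monotone functions of $|t|$, always
with respect to the probability measure with density $Nt^2$ on $S$. It says that
two nondecreasing functions have nonnegative covariance.

(a) An odd function $h(t)$ contains only harmonics of odd degree. The eigenvalues
of degree one and three are $N-1$ and $3N+3$. So an integration by parts gives
\begin{equation}\label{eq:gs}
(2N+4)|\Pi h|_S^2\le\av{(1-t^2)h_t^2}-(N-1)|h|_S^2
=\av{(1-t^2)(h_t-h/t)^2}=:Z(h).
\end{equation}
For $h=u(r,\cdot)$ or $h=f(r,\cdot)$, the function $h^2/t^2$ is nondecreasing in
$|t|$. By Chebyshev's inequality,
\[
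\av{(1-t^2)h^2}\le\frac{N-1}{N+2}|h|_S^2,\qquad
\av{(1-t^2)h^2/t^2}\le(N-1)|h|_S^2 .
\]
For $t>0$, Proposition~\ref{prop:profile} gives $0\le u_t-u/t\le bu$ and
$0\le f_t-f/t\le(\eps/t+(1+\eps)b)f$. Hence
\begin{equation}\label{eq:Z}
Z(u)\le\bigl(\tfrac35\eps_N\bigr)^2(N-1)|u|_S^2,\qquad
Z(f)\le\bigl(\tfrac74\eps_N\bigr)^2(N-1)|f|_S^2 .
\end{equation}
Write $\mu=|u(1,\cdot)|_S^2$. Since $(\frac35\eps_N)^2\le0.0225$, we get from
\eqref{eq:gs} and \eqref{eq:Z} that $g(1)^2\ge0.988\,\mu$ and
\begin{equation}\label{eq:T1}
(N-1)\mu\le T(1)\le1.0225\,(N-1)\mu,\qquad (N-1)g(1)^2\ge0.96\,T(1).
\end{equation}
Another integration by parts and Proposition~\ref{prop:profile}(b) give
\[
(N-1)\av{t^2u^2}=\av{(1-t^2)(u^2+2tuu_t)}\le(3+2b)\av{(1-t^2)u^2}.
\]
So $\av{y^2u^2}\le(3+2b)|u|_S^2\le(2.1)^2|u|_S^2$. Since $|f|\le(1+y/6)|u|$, we
obtain
\begin{equation}\label{eq:f}
|f|_S\le1.35\,|u|_S .
\end{equation}
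Consequently $1\le P(1)\le1.35\,\mu$, and
$\gamma\ge(N-1)/(1.35(N+2))\ge\frac16$. The first nontrivial Steklov eigenvalue of
$B$ is $1$, so $\lambda=\|\nabla u\|_2^2\ge N\mu$. With \eqref{eq:T1} this gives
the upper bound for $\gamma$. Finally,
$T(r)\ge(N-1)g(r)^2/r^2\ge0.96\,T(1)$ by Lemma~\ref{lem:g} and \eqref{eq:T1}.

\smallskip
(b) By \eqref{eq:gs}, \eqref{eq:Z} and \eqref{eq:f}, the left hand side is at most
\[
\frac35\cdot\frac74\cdot1.35\;\eps_N^2\,\frac{(N-1)\mu}{N+2}.
\]
The last fraction is at most $\gamma$, and $\eps_N^2\le\eta/16$ by \eqref{eq:eta}.
This proves (b).

\smallskip
(c) Put $z=u/t$ and $\psi=(1-t^2)^2(1+b|t|)^4$. By
Proposition~\ref{prop:profile} we have $r^4G^2\le\psi z^4$, and $0\le z_t\le bz$
for $t>0$. The logarithmic derivatives of $\psi z^2/t^2$ and of $\psi/t^2$ on
$(0,1)$ are at most $6b-4t-2/t<0$. Two applications of Chebyshev's inequality give
\[
\av{\psi z^4}\le\av{\psi z^2}\,N|u|_S^2\le\av{\psi}\,N^2|u|_S^4 .
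\]
Since $r^2T\ge(N-1)|u|_S^2$ and $\av{(1-t^2)^2}=\frac{N^2-1}{N(N+2)}$, it follows
that
\[
\frac{\av{G^2}}{T^2}\le\frac{N^2\av\psi}{(N-1)^2}
=\Bigl(1+\frac1d\Bigr)\av{(1+b|t|)^4}_*\,,
\]
where $\av{\cdot}_*$ is the average over $S^{N+3}$. A standard Gaussian vector in
$\R^{N+4}$ has mean length at least $\sqrt{N+3}$, and its length is independent of
its direction. So, for $k=1,2,3,4$, the moment $\av{y^k}_*$ is at most the $k$-th
absolute moment of a standard normal variable, and hence at most $0.8$, $1$, $1.6$,
$3$, respectively. As $b|t|\le0.15\,y$, we get $\av{(1+b|t|)^4}_*\le1.64$. Thus
$|\Pi G|_S^2\le\av{G^2}-T^2\le\sigma^2T^2$.

\smallskip
(d) For a function $\Phi$ of $r$, let
$\widehat\Phi(r)=Nr^{-N}\int_0^r\Phi(s)s^{N-1}ds$ be its mean over the ball $B_r$.
If $\Phi$ is nondecreasing, so is $\widehat\Phi$. We multiply \eqref{eq:pde} by
$x\cdot\nabla u$ and by $u$, and we integrate over $B_r$. This gives
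\begin{align*}
\frac{N-2}{N}\int_{B_r}|\nabla u|^2-\frac{2\lambda}{p}r^N\widehat P
&=r^N\Bigl(T-\av{u_r^2}-\frac{2\lambda}{p}P\Bigr),\\
\int_{B_r}|\nabla u|^2&=\lambda r^N\widehat P+Nr^{N-1}\av{uu_r}.
\end{align*}
Let $R(r)$ be $\lambda$ times the left hand side of (d). Eliminating the Dirichlet
integral and subtracting the resulting identity at $r=1$, we find
\begin{equation}\label{eq:R}
R(r)=\av{u_r^2}+\frac{N-2}{r}\av{uu_r}
+\lambda\Bigl(\frac2p-\frac{N-2}{N}\Bigr)\bigl(\widehat P(1)-\widehat P(r)\bigr).
\end{equation}
All three terms are nonnegative. Moreover, Proposition~\ref{prop:profile}(a) and
Chebyshev's inequality give
\[
\av{uu_r}\ge gg',\qquad \lambda\av{fu_r}\ge Fg' .
\]
If $N\ge3$, we keep only the second term in \eqref{eq:R}. By Lemma~\ref{lem:g},
\[
R(r)\ge(N-2)g(1)^2(1-r^2)\ge\frac{2(N-2)}{N}g(1)^2(1-r^N).
\]
If $N=2$, put $\Phi(r)=2\int_0^rFg'$. Then $\frac{2\lambda}pP-\Phi$ is
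nondecreasing, so the third term in \eqref{eq:R} is at least
$\widehat\Phi(1)-\widehat\Phi(r)$. By \eqref{eq:g}, $r^2\Phi'=(g^2-r^2g'^2)'$, and
hence $\widehat\Phi'=2r^{-3}(g^2-r^2g'^2)$. Using $\av{u_r^2}\ge g'^2$ and
Lemma~\ref{lem:g}, we obtain
\begin{align*}
R(r)&\ge g'(r)^2+2\int_r^1\Bigl(\frac{g(s)^2}{s^2}-g'(s)^2\Bigr)\frac{ds}{s}\\
&\ge g'(r)^2+(1-r^2)\bigl(g(1)^2-g'(r)^2\bigr)_+\ \ge\ g(1)^2(1-r^2).
\end{align*}
In both cases (d) follows from \eqref{eq:T1}.
\end{proof}

\section{The isoperimetric inequality}\label{sec:proof}

In this section we prove Theorem~\ref{thm:main}. Let $\Omega$ be open with
$m(\Omega)=1$. Following Weinberger \cite{We}, we translate $\Omega$ so that
\begin{equation}\label{eq:center}
\int_\Omega g(\min\{|x|,1\})\frac{x}{|x|}=0 .
\end{equation}
For this, let $\Psi(s)=\int_0^sg(\min\{r,1\})\,dr$ and place the origin at a
minimum point of the coercive $C^1$-function
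$\xi\mapsto\int_\Omega\bigl(\Psi(|x-\xi|)-\Psi(|x|)\bigr)$; compare \cite{La}. We
put
\[
\Omega_+=\Omega\setminus B,\qquad\Omega_-=B\setminus\Omega,\qquad
\delta=m(\Omega_+)=m(\Omega_-)\le1,
\]
and
\[
\Gamma_+=\int_{\Omega_+}(1-r^{-2}),\qquad
\Gamma_-=c\int_{\Omega_-}(1-r^N),\qquad\Gamma=\Gamma_++\Gamma_- .
\]
The gain mentioned in the introduction will be at least $\gamma\Gamma$. The next
lemma shows that $\Gamma$ also controls the way in which integrals over $\Omega$
depend on the axis. It involves the constants
\[
C_+=\frac43+\frac{2N}{3\log(1+2d/3)},\qquad C_-=\frac1{c\sqrt d}.
\]

\begin{Lem}\label{lem:fluct}
Let $H(r,t)$ be bounded and measurable, with $H(r,t)=j(r)H_1(t)$ and
$0\le j(r)\le1$ for $r>1$. Suppose that $|\Pi H_1|_S\le M_+$ and that
$|\Pi H(r,\cdot)|_S\le M_-$ for $r<1$. Then the function
\[
\mathcal H(e)=\int_{\Omega_+}H\Bigl(|x|,\frac{x\cdot e}{|x|}\Bigr)
-\int_{\Omega_-}H\Bigl(|x|,\frac{x\cdot e}{|x|}\Bigr),\qquad e\in S,
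\]
satisfies $|\Pi\mathcal H|_S^2\le(C_+M_+^2+C_-M_-^2)\,\Gamma$.
\end{Lem}

\begin{proof}
Let $h=\Pi h$ with $|h|_S=1$. For $\omega\in S$, let $Y(r\omega)$ be the average of
$H(r,\omega\cdot e)h(e)$ over $e\in S$, and define $Y_1(\omega)$ in the same way
from $H_1$. Then $\av{\mathcal Hh}=\int_{\Omega_+}Y-\int_{\Omega_-}Y$. We have
\begin{equation}\label{eq:Y}
|Y_1|\le M_+,\qquad\av{Y_1}=0,\qquad|Y_1|_S^2\le M_+^2/d ,
\end{equation}
and the same holds for $Y(r\,\cdot)$, $r<1$, with $M_-$ in place of $M_+$. The
first bound is the Cauchy-Schwarz inequality. For the other two statements, recall
that by the Funk-Hecke formula the kernel $H_1(\omega\cdot e)$ acts on the
harmonics of degree $k$ as a scalar $\nu_k$. If $d_k$ is the dimension of this
space, then $\sum_{k\ge2}d_k\nu_k^2=|\Pi H_1|_S^2$, so $\nu_k^2\le M_+^2/d$ for
$k\ge2$.

We first consider $\Omega_+$. Let
$\rho(\omega)=\int_1^\infty 1_{\Omega}(r\omega)Nr^{N-1}dr$. Then $\av\rho=\delta$
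and $\int_{\Omega_+}Y\le\av{|Y_1|\rho}$. The function
\[
\Theta(s)=s+\frac{Ns}{2\log(1+s)}=s+\frac N2\int_0^1(1+s)^\tau d\tau
\]
is positive, increasing and concave. From $1-e^{-x}\ge x/(1+x)$ we get
$1-(1+s)^{-2/N}\ge s/\Theta(s)$. Let $\alpha+\beta s$ be the tangent of $\Theta$ at
$s=2d/3$. On each ray we use the variable $s=r^N-1$. Since $1-r^{-2}$ is
increasing,
\[
\Gamma_+\ge\Bigl\langle\int_0^\rho\bigl(1-(1+s)^{-2/N}\bigr)ds\Bigr\rangle
\ge\Bigl\langle\int_0^\rho\frac{s\,ds}{\alpha+\beta s}\Bigr\rangle
\ge\Bigl\langle\frac{\rho^2}{2\alpha+\frac43\beta\rho}\Bigr\rangle ,
\]
where the last step is Jensen's inequality for the measure $s\,ds$. By the
Cauchy-Schwarz inequality and \eqref{eq:Y},
\[
\av{|Y_1|\rho}^2\le\Gamma_+\av{Y_1^2(2\alpha+\tfrac43\beta\rho)}
\le\Gamma_+M_+^2\Bigl(\frac{2\alpha}d+\frac{4\beta}3\Bigr)=C_+M_+^2\Gamma_+ ,
\]
because the last bracket equals $\frac2d\Theta(2d/3)=C_+$.

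Now we consider $\Omega_-$. For $\kappa\ge0$ we have
$-Y\le\kappa M_-+(1-\kappa)_+(-Y)_+$ in $B$. By \eqref{eq:Y}, the average of
$(-Y)_+$ over each sphere is at most $M_-/(2\sqrt d)$. Taking
$\kappa=\tau c(1-r^N)$ with $\tau>0$, we obtain
\[
-\int_{\Omega_-}Y\le M_-\Bigl(\tau\Gamma_-+\frac1{4\tau c\sqrt d}\Bigr).
\]
The infimum over $\tau$ is $M_-\sqrt{C_-\Gamma_-}$. Altogether
$|\Pi\mathcal H|_S\le M_+\sqrt{C_+\Gamma_+}+M_-\sqrt{C_-\Gamma_-}$, and the lemma
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} (completed)]
Let $p\in J$. For $e\in S$ we define the bounded Lipschitz function
\[
U_e(x)=u\Bigl(\min\{|x|,1\},\frac{x\cdot e}{|x|}\Bigr),
\]
and we put
\[
I(e)=\int_\Omega|U_e|^p,\qquad M(e)=\int_\Omega U_e,\qquad
\varphi(e)=\int_\Omega|U_e|^\eps U_e .
\]
We only count a part of the Dirichlet energy which is saved on $\Omega_-$. Define
$\chi(r)\in(0,1]$ by
\[
\chi T/\lambda=\min\bigl\{T/\lambda,\ \gamma+\gamma c(1-r^N)\bigr\},
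\]
and, with $t=x\cdot e/|x|$, let
\[
a(e)=1+\frac1\lambda\int_{\Omega_+}r^{-2}G(1,t)
-\frac1\lambda\int_{\Omega_-}\chi(r)G(r,t).
\]
Then $0\le\int_\Omega|\nabla U_e|^2\le\lambda a(e)$. By convexity,
$\int_\Omega|U_e-M|^p\ge I-pM\varphi$. Let $\varrho=\lambda_p(\Omega)/\lambda$.
Using $U_e-M(e)$ as a test function on $\Omega$, we get
\begin{equation}\label{eq:test}
\varrho^{p/2}(I-pM\varphi)\le a^{p/2}
\le1+\frac p2(a-1)+\Bigl(\frac p2-1\Bigr)(a-1)^2\qquad\text{on }S .
\end{equation}
The second inequality is the weighted arithmetic-geometric mean inequality for $a$
and $a^2$. We shall average \eqref{eq:test} over $e$.

\smallskip
\emph{The gain.} Put
\begin{align*}
D_1&=1-\av a=\gamma\Gamma_++\int_{\Omega_-}(\chi T/\lambda-\gamma),\\
D_2&=\frac2p\bigl(\av I-1\bigr)=\frac2p\int_{\Omega_-}\bigl(P(1)-P(r)\bigr)\ge0,
\end{align*}
and $D=D_1+D_2$. Proposition~\ref{prop:sph}(d) and the definition of $\chi$ give
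$D\ge\gamma\Gamma$. Since $\Gamma_-\ge c\delta^2/2$ and $c\ge0.96/N$, we have
\begin{equation}\label{eq:D}
D\ge\gamma\Gamma\ge0.48\,\gamma\delta^2/N .
\end{equation}

\emph{The loss due to the mean value.} The functions $M$ and $\varphi$ are odd in
$e$. The component of degree one of $M$ vanishes by \eqref{eq:center}. Hence
$\av{M\varphi}=\av{\Pi M\,\Pi\varphi}$. The integrals of $U_e$ and $|U_e|^\eps U_e$
over $B$ vanish, so Lemma~\ref{lem:fluct} applies to $M$ and to $\varphi$. With
Proposition~\ref{prop:sph}(b) it gives
\begin{equation}\label{eq:loss1}
2|\av{M\varphi}|\le0.089\,\eta\,(C_++C_-)\,D .
\end{equation}

\emph{The loss due to the exponent.} The function $a$ is even in $e$, so
$\av{(a-1)^2}=D_1^2+|\Pi a|_S^2$. By Proposition~\ref{prop:sph}(c), we may apply
Lemma~\ref{lem:fluct} to $a-1$ with $M_+=\sigma\gamma$ and
$M_-=(1+c)\sigma\gamma$. Moreover, $\eta D_1^2\le D$. If $D_1\ge0$, this holds
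because $D_1\le\min\{1,D\}$. If $D_1<0$, then $|D_1|\le0.04\,\gamma\delta$ by
Proposition~\ref{prop:sph}(a), and we use $\eta\le18/N$ and \eqref{eq:D}. With
\eqref{eq:eta} we conclude that
\begin{equation}\label{eq:loss2}
\Bigl(1-\frac2p\Bigr)\av{(a-1)^2}
\le\frac19\Bigl[1+\eta\,\gamma\sigma^2\bigl(C_++(1+c)^2C_-\bigr)\Bigr]D .
\end{equation}

\emph{Comparison.} The following table gives upper bounds for the constants. The
last column bounds the sum of the coefficients of $D$ in \eqref{eq:loss1} and
\eqref{eq:loss2}.
\[
\begin{array}{c|cccc|c}
 &\eta C_+&C_-&(1+c)^2C_-&\gamma\sigma^2&\text{sum}\\ \hline
N=2&2.91&0.74&2.83&0.75&0.92\\
N=3&2.70&1.40&2.44&0.66&0.86\\
N\ge4&3.87&1.05&1.82&0.66&0.97
\end{array}
\]
The first two rows follow by substitution, using Proposition~\ref{prop:sph}(a). For
the third row, note that $1+2d/3=(N^2+N+1)/3$. So $\eta C_+$ increases for
$4\le N\le18$ and decreases for $N\ge18$, and its maximum is
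$\frac43+12/\log\frac{343}3<3.87$. Next, $c\le0.32$, and $C_-\le25/24$ is
equivalent to $(N-4)(N^2+N-4)\ge0$. Finally,
\[
\frac{N-1}N\sigma^2=0.64-\frac{0.64}N+\frac{3.28}{N(N+2)}\le0.64
\qquad\text{for }N\ge4 .
\]

Put $X=\frac2p+D_2-2\av{M\varphi}$. We multiply \eqref{eq:test} by $2/p$ and
average over $S$. By the table,
\[
\varrho^{p/2}X\le\frac2p\av{a^{p/2}}
\le X-D+2\av{M\varphi}+\Bigl(1-\frac2p\Bigr)\av{(a-1)^2}\le X-0.03\,D .
\]
If $D>0$, this shows that $X>0$. If $D=0$, then $\delta=0$ and $X=2/p>0$. Since
$D_1\ge-0.05$ and $2|\av{M\varphi}|\le D$, we also have $X\le2(1+D)$. As
$\frac89\le\frac2p\le1$, it follows that
\[
\varrho\le\Bigl(1-\frac{0.015\,D}{1+D}\Bigr)^{2/p}\le1-\frac{D}{75(1+D)} .
\]
By \eqref{eq:D}, $\gamma\ge\frac16$ and $\cA(\Omega)\le2\delta$, we have
$D\ge\cA(\Omega)^2/(50N)$. The latter number is at most $0.04$. Hence
$\varrho\le1-\cA(\Omega)^2/(3900N)$, and \eqref{eq:main} is proved for $p\in J$.

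It remains to consider $N\ge18$ and the exponent $2^*$. For $p<2^*$, H\"older's
inequality gives $\lambda_{2^*}(\Omega)\le\lambda_p(\Omega)$. Testing with a fixed
minimizer for $\lambda_{2^*}(B)$ gives
$\limsup_{p\nearrow2^*}\lambda_p(B)\le\lambda_{2^*}(B)$. So \eqref{eq:main} for the
critical exponent follows by letting $p\nearrow2^*$.
\end{proof}

\section{Appendix}

We prove the inequality which was used for the barrier in
Section~\ref{sec:profile}. Recall that $y=\sqrt{N+2}\,t$ and $bt=\frac35\eps_Ny$
for $t>0$.

\begin{Lem}\label{lem:app}
Let $0<t\le1$ and $0<s\le ye^{bt}$. Then $s^\eps\le1+y/6$ and
\[
\eps\lambda s^\eps(1+bt)\le b\Bigl(\frac2t+(N+1)t+2bt^2\Bigr).
\]
\end{Lem}

\begin{proof}
Put $w=\min\{y,\sqrt{20}\}$. We have
\[
bt\le\tfrac3{20}w,\qquad\max\{1,y\}^{\eps_N}\le\max\{1,w\}^{1/4}.
\]
This is clear if $w=y$. Otherwise $N>18$, and we use that $b$ and
$(N+2)^{\eps_N/2}$ decrease in $N$ for $N\ge18$. Consequently
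$s^\eps\le\max\{1,w\}^{1/4}e^{3w/80}$. The function $w^{1/4}e^{3w/80}$ is concave
on $(0,20/3]$. Its tangent at $w=4$ is $\sqrt2\,e^{3/20}(w+6)/10\le1+w/6$. Also
$e^{3w/80}\le1+w/6$ for $w\le1$. Thus $s^\eps\le1+w/6\le1+y/6$.

Next,
\[
\frac35\Bigl(w+\frac2w\Bigr)-\Bigl(1+\frac w6\Bigr)\Bigl(1+\frac{3w}{20}\Bigr)
=\frac{(6-w)(3w^2-16w+24)}{120\,w}\ge0,
\]
and $w+2/w\le y+2/y$. Hence
$\eps\lambda s^\eps(1+bt)\le\frac35\eps_N\lambda(y+2/y)$. On the other hand,
\[
b\Bigl(\frac2t+(N+1)t+2bt^2\Bigr)
=\frac35\eps_N\Bigl[(N+1)\Bigl(y+\frac2y\Bigr)+\frac2y+\frac65\eps_Ny^2\Bigr].
\]
By the bound for $\lambda$ in Lemma~\ref{lem:gap}, it suffices to check that
\[
3y^2+6\le2(N+5)+\tfrac65\eps_N(N+5)y^3 .
\]
This is obvious for $y\le1$. For $y\ge1$ it follows from $y^2\le N+2$ and
$\frac65\eps_N(N+5)\ge1$.
\end{proof}

\end{document}
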